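# On Histograms for High-Dimensional Streams

Claude

*Autonomous unpublished manuscript*

## Abstract

Chawla et al. proposed histograms with randomly chosen centers as summaries from which to estimate the costs of the minimum spanning tree and of facility location. We determine the memory needed to estimate both costs in one pass over a dynamic stream of points in $\mathbb R^d$. Let $D=\min\{d,\log n\}$. First, using overlapping cells with random centers, we obtain an $O(\alpha)$-approximation in space $2^{O(D/\alpha^2)}$, up to polynomial factors. Second, we prove that every $\alpha$-approximation needs space $2^{\Omega(D/\alpha^2)}$, again up to polynomial factors. In particular, a constant-factor approximation in polylogarithmic space is impossible, and the best factor in that regime is $\Theta(\sqrt{\log n/\log\log n})$.

## 1 Introduction

In a geometric stream, points are inserted and deleted one at a time, and an observer with little memory must finally report a statistic of the points that remain. Two of the basic statistics, studied since the work of Indyk [14], are the cost of a minimum spanning tree and the cost of facility location. In low dimension both can be approximated within a constant factor. In high dimension the tradeoff between memory and accuracy has remained open. It was not known whether a constant factor is possible in one pass and polylogarithmic space.

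The same two statistics appear in the work of Chawla, Dwork, McSherry and Talwar on private histograms [6]. They draw centers at random, form round cells about them, and subdivide until the cells hold few points. The randomness makes it unlikely that a point is cut off from its neighbors, so the cells retain enough local geometry to estimate both costs.

Our summaries of streams also have cells with random centers. A small memory can hold only a sample of the cells, so a sampled cell must reveal the neighborhood of a point by itself. We therefore let the cells overlap, and ask a cell to contain each *given* neighbor with high probability. This is much cheaper than containing an entire ball. Our second contribution is a lower bound showing that the resulting tradeoff is optimal.

### 1.1 Summary of Results

**Review of the Streaming Model.** A stream inserts and deletes points of $\{1,\dots,\Delta\}^d$. Only absent points are inserted, only present points are deleted, and at most $n\le\Delta^d$ points are present at any time. The final set is $X$. We write MST for the length of its Euclidean minimum spanning tree. For an opening cost $f>0$, we write
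$$\mathrm{FL}=\min_{F\subset\mathbb R^d}\Big(f|F|+\sum_{x\in X}\mathrm{dist}(x,F)\Big).$$

**Notation.** The norm is Euclidean, and $B(x,r)$ is a closed ball. We write poly for $(d\log\Delta)^{O(1)}$, and assume that $f$ has poly bits. We set $D=\min\{d,\lfloor\log_2 n\rfloor\}$ and assume $D\ge2$.

**Definition 1.1.** *An algorithm $\alpha$-approximates a cost if, on every stream, it reads the stream once and with probability at least $2/3$ outputs a number between the cost and $\alpha$ times the cost.*

The best earlier algorithms known to us are the following.

**Theorem 1.1.** [8, 9, 10] *In* poly *space one can approximate* MST *within $\tilde O(\log n)$ and* FL *within $O(d/\log d)$. In space $n^{O(\varepsilon)}\cdot$*poly *one can approximate* MST *within $\tilde O(\varepsilon^{-2})$ and* FL *within $O(\varepsilon^{-1})$.*

Polynomial lower bounds were known only for factors below $1.10$ for MST [8] and below $1.085$ for FL [10]. We improve all four algorithms and match the improvements from below.

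**Algorithms from Overlapping Histograms.** Sections 2 and 3 prove the following.

**Theorem 1.2.** *For every $\alpha\ge1$, both* MST *and* FL *can be $O(\alpha)$-approximated with $2^{O(D/\alpha^2)}\cdot$*poly *bits of memory, including the random bits.*

The algorithms are linear sketches. We optimize only their space; their update time is not polynomial.

**A Matching Lower Bound.** Section 4 proves the converse.

**Theorem 1.3.** *There is a constant $c>0$ such that, for every $\alpha\ge1$, any algorithm that $\alpha$-approximates* MST*, or* FL*, uses at least $2^{cD/\alpha^2}/D^{O(1)}$ bits. This holds for $\Delta=2$, on streams of length at most $2^D$, and with free access to random bits.*

Together the two theorems determine the best approximation factor for both problems. In the table, $\log\Delta\le D^{O(1)}$.

| Regime | Space | Optimal factor |
|---|---|---|
| $d\le\log n$ | poly | $\Theta(\sqrt{d/\log d})$ |
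| $\log n\le d\le\log^{O(1)}n$ | $\log^{O(1)}n$ | $\Theta(\sqrt{\log n/\log\log n})$ |
| $\log n\le d\le\log^{O(1)}n$ | $n^{\varepsilon}$, for small fixed $\varepsilon$ | $\Theta(1/\sqrt\varepsilon)$ |

### 1.2 Related Work

Constant-factor algorithms with space exponential in $d$ are due to Frahling, Indyk and Sohler [13] and to Lammersen and Sohler [19]. The facility location algorithm of [10] uses *consistent hashing*, a partition in which every small ball meets few cells; its $O(d/\log d)$ factor is still the one quoted in [5]. If the cells are $\alpha$ times wider than the balls, such a partition must let balls meet $2^{\Omega(d/\alpha)}$ cells [12]. Overlapping cells are how we get past this barrier.

Several of our ingredients are borrowed. Storing a point in many cells while querying few is the principle of asymmetric near-neighbor filters [2], and our random marks are those of correlated sampling [18]. Estimating MST by counting small components goes back to [7], and discarding crowded vertices appears in [8]. Our treatment of FL follows [20, 4, 21]. The lower bound uses the quotient of the cube by a code, as in Khot and Naor [17], and a hybrid argument over players, as in [16]. Hiding the relevant input among items that are later deleted is familiar from dynamic matching [3, 11].

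## 2 Overlapping Histograms

In this section we show how to sample points together with their neighborhoods. Section 2.1 defines the cells, and Section 2.2 turns them into a sketch. Here and in Section 3 we may assume $\alpha\le\sqrt d$, since at $\alpha=\sqrt d$ the space is already poly.

### 2.1 Cells with random centers

Fix a radius $R\ge1$, an error $\delta\in(0,1)$, and an *intensity* $\eta\in\{1,\frac12,\frac14,\dots\}$. Put
$$\sigma=\alpha R/\sqrt d,\qquad \Lambda=\lceil 2e^{d/\alpha^2}/\delta\rceil .$$
Let $\gamma$ be the distribution on $\mathbb Z^d$ proportional to $e^{-\|z\|^2/2\sigma^2}$. For $\|z\|\le3\alpha R$, fix a dyadic rational $w(z)\in[\gamma(z)/2,\gamma(z)]$. The potential centers $z\in\mathbb Z^d$ receive pairwise independent marks $\theta_z$, uniform in $[0,1)$.

**Definition 2.1.** *The center $z$ is a* home *of $p\in\mathbb Z^d$ if $\|z-p\|\le2\alpha R$ and $\theta_z<\eta\, w(z-p)$. It* records *$q\in\mathbb Z^d$ if $\|z-q\|\le3\alpha R$ and $\theta_z<\eta\Lambda\, w(z-q)$.*

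A home of $p$ records $p$, and it records only points of $B(p,5\alpha R)$. In our applications the centers lie in a bounded box, and all thresholds are dyadic numbers of poly bits. So marks of poly bits suffice, and they are generated by a seed of poly bits.

**Lemma 2.1.** *For all $p,q\in\mathbb Z^d$:*

*(a) the expected number of homes of $p$ lies in $[3\eta/8,\eta]$;*

*(b) the expected number of centers that record $q$ is at most $\eta\Lambda$;*

*(c) if $\|p-q\|\le R$, the expected number of homes of $p$ that do not record $q$ is at most $\eta\delta$.*

*Proof.* By Poisson summation, $\sum_z e^{-\|z-y\|^2/2\sigma^2}$ is largest at $y=0$. Completing the square gives
$$E_{z\sim\gamma}\,e^{\langle y,z\rangle}\le e^{\sigma^2\|y\|^2/2}. \tag{1}$$
In particular $E\|z\|^2\le d\sigma^2=\alpha^2R^2$, so $\gamma$ gives mass at least $3/4$ to $B(0,2\alpha R)$. This proves (a), and (b) is immediate.

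For (c), a home $z$ of $p$ is within $3\alpha R$ of $q$. If it does not record $q$, then $\gamma(z-p)>\frac\Lambda2\gamma(z-q)$. With $v=p-q$, the expected number of such homes is therefore at most
$$\frac{2\eta}{\Lambda}\,E_{z\sim\gamma}\frac{\gamma(z)}{\gamma(z+v)}\le\frac{2\eta}\Lambda\, e^{\|v\|^2/\sigma^2}\le\eta\delta,$$
where the first inequality is (1). □

### 2.2 Counting from a sample of cells

Let $V\subset\mathbb Z^d$ be the support of a vector of counters updated by the stream, with at most two counters per point. Coordinates, counters and $R$ have poly bits. A *test* $Q(p,S)$ is a predicate of a set $S\subseteq V$, its counters, and a point $p\in S$.

**Definition 2.2.** *The test is $(R,K)$-local if every $p\in V$ lies in a set $S_p\subseteq V\cap B(p,R)$ of size at most $K$ such that $Q(p,S)=Q(p,V)$ whenever $S_p\subseteq S\subseteq V$. The point $p$ is* crowded *if $|V\cap B(p,5\alpha R)|>K$.*

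**Lemma 2.2.** *Let $Q$ be $(R,K)$-local and computable in polynomial space. Let $N_1$ count the points $p$ with $Q(p,V)$ true, and let $N_0$ count those among them that are not crowded. For $0<\varepsilon<1$, a linear sketch of $e^{d/\alpha^2}(K/\varepsilon)^{O(1)}\cdot$*poly *bits returns $Y\ge0$ such that, with probability at least $1-\varepsilon$,*
$$\tfrac38N_0-\varepsilon|V|\le Y\le N_1+\varepsilon|V|,$$
*and moreover $Y=N_1$ if $|V|\le1$.*

*Proof.* We use two standard linear sketches for integer vectors whose indices and entries have $b$ bits. A vector with at most $s$ nonzero entries can be recovered from $O(sb)$ bits, namely $2s$ power sums modulo a prime. The size of the support can be estimated within a factor 2, with failure probability $\varepsilon/4$, from $(b\log(4/\varepsilon))^{O(1)}$ bits [15].

Put $\delta=\varepsilon/2K$ and $T=16K/\varepsilon^3$. We maintain three things:

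- an estimate $\hat v\in[|V|,2|V|]$, using independent randomness;
- a recovery sketch for $V$, with capacity $2T$ points;
- for each of poly many intensities $\eta$, a recovery sketch for the pairs $(z,q)$ such that $z$ records $q\in V$, with their counters, with capacity $16T\Lambda/\varepsilon$ pairs.

An update to $q$ is processed by enumerating the centers in $B(q,3\alpha R)$.

If $\hat v\le2T$, we recover $V$ and return $N_1$. Otherwise we choose $\eta$ with $2T\le\eta\hat v<4T$, so that $T\le\eta|V|<4T$. By Lemma 2.1(b) and Markov's inequality, the pairs at this intensity are recovered with probability at least $1-\varepsilon/4$.

Let $V_z$ be the set of points of $V$ recorded by $z$. If $|V_z|>K$, put $F_z=0$. Otherwise let $F_z$ count the points $p\in V_z$ for which $z$ is a home and $Q(p,V_z)$ is true. Return $Y=\eta^{-1}\sum_zF_z$.

By Lemma 2.1(c), the expected number of homes of $p$ that miss part of $S_p$ is at most $K\eta\delta=\eta\varepsilon/2$. At every other home, $Q(p,V_z)=Q(p,V)$. If $p$ is not crowded, then all its homes have $|V_z|\le K$. Lemma 2.1(a) now gives
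$$\tfrac38N_0-\tfrac\varepsilon2|V|\le E[Y]\le N_1+\tfrac\varepsilon2|V|.$$

Each $F_z\in[0,K]$ depends only on $\theta_z$, and $\sum_zE[F_z]\le\eta|V|$. Hence $\mathrm{Var}\,Y\le K|V|/\eta$. By Chebyshev's inequality, $Y$ deviates from its mean by more than $\varepsilon|V|/2$ with probability at most $4K/(\varepsilon^2T)=\varepsilon/4$. □

## 3 Estimating Costs from Histograms

We now prove Theorem 1.2. Lemma 2.2 may lose the crowded points, so in each problem the task is to show that the uncrowded points account for an $\Omega(1/\alpha)$ fraction of the cost. We produce estimates between $\Omega(1/\alpha)$ and $O(1)$ times the cost; rescaling then meets Definition 1.1.

It suffices to achieve space $2^{O(d/\alpha^2)}\cdot$poly. Indeed, a random sign matrix with $O(\log n)$ rows preserves all distances in $X$ within a factor 2, after scaling, with probability $0.99$ [1]. Both costs are determined up to constants by these distances, because restricting the facilities to $X$ at most doubles FL.

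For a scale $t$, take a grid whose side is the power of two in $(t/8\sqrt d,\ t/4\sqrt d]$. If the side exceeds 1, shift the grid by a uniform integer vector modulo the side. Let $g_t(x)$, the *vertex* of $x$, be the center of its grid cell. For integer points $x,y$,
$$\|g_t(x)-x\|\le t/8,\qquad \Pr[g_t(x)\ne g_t(y)]\le 8d\,\|x-y\|/t. \tag{2}$$
We apply Lemma 2.2 to sets of vertices, identifying the grid with $\mathbb Z^d$.

### 3.1 Facility location

Assume $X\neq\emptyset$, which a counter can check. The *levels* are the numbers $t=f/2^i$ with $0\le i\le\lceil\log_2(100n)\rceil$. A pairwise independent hash gives every point a level $\ell(x)$, with $\Pr[\ell(x)\le t]=t/f$ for each level $t$. Put
$$X_t=\{x\in X:\ell(x)\le t\},\qquad V_t=g_t(X_t).$$
Each vertex counts its points, and separately its points of level exactly $t$.

The test at level $t$ accepts $p$ if $p$ holds exactly one point, that point has level $t$, and no other vertex of $S$ is within $2t$ of $p$. It is $(2t,2)$-local. Let $Y_t$ be the estimate from Lemma 2.2.

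**Theorem 3.1.** *For a sufficiently small $\varepsilon=1/$*poly*, with probability at least $0.9$ the number $f(1+\sum_tY_t)$ lies between $\Omega(\mathrm{FL}/\alpha)$ and $O(\mathrm{FL})$.*

*Proof.* Fix a solution $F\subseteq X$ of cost at most $2\mathrm{FL}$, and put $d_x=\mathrm{dist}(x,F)$. By (2),
$$E|V_t|\le|F|+\sum_x\frac tf\cdot\frac{8d\,d_x}t\le 16d\,\mathrm{FL}/f.$$
So we can choose $\varepsilon$ such that, with probability $0.98$, all the sketches succeed and their total error $\varepsilon\sum_t|V_t|$ is an arbitrarily small constant multiple of $\mathrm{FL}/\alpha f$.

For the upper bound, call $x$ *accepted* if its vertex passes the test on $V_{\ell(x)}$. Then no other point of $X_{\ell(x)}$ lies within $\ell(x)$ of $x$. Each facility serves at most one accepted point with $d_x\le\ell(x)/2$, since of two such points, the one of larger or equal level would not be accepted. Also $\Pr[\ell(x)<2d_x]\le2d_x/f$. The expected number of accepted points is thus at most $4\mathrm{FL}/f$. Markov's inequality, with failure probability $0.01$, and $f\le \mathrm{FL}$ give the upper bound.

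For the lower bound, let $r_x$ be the largest level $t$ with $|X\cap B(x,11\alpha t)|\le f/100t$. The lowest level qualifies and the highest does not. Hence $B(x,22\alpha r_x)$ holds more than $f/200r_x$ points of $X$. We claim that
$$\mathrm{FL}\le(66\alpha+200)\sum_xr_x. \tag{3}$$

Scan the points by increasing $r_x$, and open $x$ unless an open facility lies within $66\alpha r_x$. The connection cost is at most $66\alpha\sum_x r_x$. The balls $B(x,22\alpha r_x)$ about open points are disjoint. Every $y\in X$ in such a ball has $r_y\ge r_x$, since otherwise $r_y\le r_x/2$ and the facility serving $y$ would have prevented the opening of $x$. So the sum of $200r_y$ over the ball exceeds $f$, which proves (3).

Call $x$ *chosen* if $\ell(x)=r_x$. The expected number $\mu$ of chosen points is at least $\sum_x r_x/2f$, so $\mathrm{FL}=O(\alpha f\mu)$. If $\mu<400$, the term $f$ in the estimate already suffices.

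Otherwise, Chebyshev's inequality gives at least $\mu/2$ chosen points with probability $0.99$. Given that $x$ is chosen, the probability that another point of $X_{r_x}$ lies within $11\alpha r_x$ is at most $1/100$. With probability $0.96$ this spoils at most $\mu/4$ chosen points. By (2), the remaining ones are accepted and uncrowded, and Lemma 2.2 gives the lower bound. □

### 3.2 Minimum spanning tree

Here a difficulty arises. A long, thin component can be recognized only by a cell as wide as the component, and that cell may be crowded. Moreover, the same part of $X$ may be lost in this way at many scales. We show that the total loss is still only a factor $O(\alpha)$.

The *thresholds* $t$ are the powers of two from $t_0\in(1/40\alpha,1/20\alpha]$ up to the first one exceeding $2\Delta\sqrt d$. Let $L$ be their number. Put $V_t=g_t(X)$, and join two vertices if their distance is at most $t$. The components of this graph induce a partition $\mathcal P_t$ of $X$.

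By (2), points within $3t/4$ of each other share a class, and each class is connected by steps of length at most $5t/4$. Thus $\mathcal P_t$ refines $\mathcal P_{2t}$. The partition $\mathcal P_{t_0}$ consists of singletons.

A *node* is a pair $(C,t)$ with $C\in\mathcal P_t$ and $C\ne X$. Its *weight* is $t$. The nodes form a forest, in which the descendants of $(C,t)$ are the nodes $(C',t')$ with $C'\subseteq C$ and $t'<t$. Let $W$ be their total weight.

If $c(u)$ counts the components of $X$ under steps of length at most $u$, then $\mathrm{MST}=\int_0^\infty(c(u)-1)\,du$ and $c(5t/4)\le|\mathcal P_t|\le c(3t/4)$. Comparing the sum with the integral gives
$$\mathrm{MST}/3\le W\le6\,\mathrm{MST}. \tag{4}$$

Let $U$ be the sum of $t|V_t|$ over the thresholds with $|V_t|\ge2$. Applying (2) to the edges of the tree gives $E[t(|V_t|-1)]\le8d\,\mathrm{MST}$. So with probability $0.99$,
$$U\le1600\,dL\cdot\mathrm{MST}. \tag{5}$$

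Let $J$ be an integer that is a sufficiently large constant multiple of $\alpha dL$, and put $K=\lceil\alpha LJ^2\rceil$. The *scale* of a node $(C,t)$ is the least power of two $R\ge\max\{t,\mathrm{diam}\,g_t(C)\}$. Note that $R\le2(t+\mathrm{diam}\,C)$. The *leader* of the node is the lexicographically first vertex of $g_t(C)$.

**Definition 3.1.** *A node $(C,t)$ with scale $R$ and leader $p$ is* big *if $|g_t(C)|>J$. It is* bad *if it is not big and $|V_t\cap B(p,10\alpha R)|>K$. Otherwise it is* good.

A node that is not big has $R\le2Jt$, and no node of threshold $t_0$ is bad. Write $W_{\rm good}$, $W_{\rm bad}$ and $W_{\rm big}$ for the three total weights. Clearly $W_{\rm big}\le U/J$.

**Lemma 3.2.** $W_{\rm bad}=O(\alpha)\cdot(W_{\rm good}+U/J)$.

*Proof.* We first cover the bad nodes by a few balls. For each pair $(t,R)$, take a maximal family of bad nodes of threshold $t$ and scale $R$ whose balls $B(p,10\alpha R)$ are disjoint. It has at most $|V_t|/K$ members. From each member choose a point $y\in X$, called an *anchor*, and put $R_y=R$ and $B_y=B(y,23\alpha R)$. Anchors arising from different pairs $(t,R)$ are counted separately.

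By maximality and (2), the class of each bad node $u$ is contained in $B_{y(u)}$ for some anchor $y(u)$ of the same scale $R_u$. Also,
$$\sum_yR_y\le4JU/K. \tag{6}$$

Put $\beta=32\alpha$. Scan the bad nodes by increasing threshold. *Select* a bad node of threshold $t$ unless it has a selected descendant $u$ with $t<\beta R_u$. The ancestors of $u$ with threshold below $\beta R_u$ have total weight at most $2\beta R_u$. Therefore
$$W_{\rm bad}\le(2\beta+1)\sum_{v\text{ selected}}R_v. \tag{7}$$

Fix a selected node $v=(C,t)$. Let $\mathcal Y_v$ be the set of anchors $y(u)$ of its selected descendants $u$. Each such $u$ has $\beta R_u\le t$, so $y(u)$ is within $3t/4$ of $C$ and hence belongs to $C$. Consequently an anchor lies in $\mathcal Y_v$ for at most $L$ selected nodes $v$.

Let $\mathcal F_v$ consist of the descendants of $v$ that are not bad and whose lowest selected ancestor is $v$. These sets are disjoint for different $v$. We claim that
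$$R_v\le9\,\mathrm{weight}(\mathcal F_v)+700\alpha\sum_{y\in\mathcal Y_v}R_y. \tag{8}$$

Consider a descendant $(C',t')$ of $v$ that is not in $\mathcal F_v$. Either it equals or lies below a selected descendant $u$ of $v$, or it is bad and unselected, and so lies above a selected node $u$ with $t'<\beta R_u$. In both cases $C'$ meets $B_y$ for some $y\in\mathcal Y_v$ with $t'<\beta R_y$.

For $t'\le t$, let $H_{t'}$ be the graph on $C$ that joins two points if they share a class of $\mathcal P_{t'}$ or a ball $B_y$ with $y\in\mathcal Y_v$. By the preceding paragraph, for $t'<t$ the number of components of $H_{t'}$ is at most
$$n_{t'}=\#\{\text{nodes of }\mathcal F_v\text{ of threshold }t'\}+\#\{y\in\mathcal Y_v:t'<\beta R_y\}.$$
Put $\Sigma=\sum_{t'<t}t'n_{t'}$. Then $\Sigma\le\mathrm{weight}(\mathcal F_v)+2\beta\sum_{y\in\mathcal Y_v}R_y$.

The graph $H_{t_0}$ has only ball edges, and $H_t$ is connected. The components of $H_{2t'}$ arise from those of $H_{t'}$ by adding at most $n_{t'}$ edges of length at most $5t'/2$. Thus $C$ is connected by the ball edges together with edges of total length at most $5\Sigma/2$. A path with the fewest edges uses each ball at most once, so
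$$\mathrm{diam}\,C\le\tfrac52\Sigma+46\alpha\sum_{y\in\mathcal Y_v}R_y.$$
Since $t>t_0$, we have $n_{t/2}\ge1$ and hence $t\le2\Sigma$. Now $R_v\le2(t+\mathrm{diam}\,C)$ yields (8).

Summing (8) over $v$ and using (6) gives
$$\sum_vR_v\le9(W_{\rm good}+W_{\rm big})+2800\,\alpha LJU/K=O(W_{\rm good}+U/J).$$
Together with (7), this proves the lemma. □

**Theorem 3.3.** MST *can be $O(\alpha)$-approximated with $e^{d/\alpha^2}\cdot$*poly *bits.*

*Proof.* By (4) and Lemma 3.2, $\mathrm{MST}=O(\alpha)(W_{\rm good}+U/J)$. Under (5), the choice of $J$ makes the second term at most $\mathrm{MST}/2$. So $W_{\rm good}=\Omega(\mathrm{MST}/\alpha)$.

Maintain $|X|$, and let each vertex count its points. For each threshold $t$ and each power of two $R\in[t,2Jt]$, use the following test. Form the component of $p$ in $S$ under steps of length at most $t$. Accept if this component has at most $J$ vertices, has scale $R$ and leader $p$, and holds fewer than $|X|$ points.

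This test is $(2R,K)$-local. If the component of $p$ in $V_t$ has at most $J$ vertices and diameter at most $R$, take it as $S_p$. Otherwise, grow a connected set from $p$, one vertex at a time, until it has more than $J$ vertices or diameter more than $R$. This set lies in $B(p,2R)$ and forces rejection.

In Lemma 2.2, $N_1$ now counts the non-big nodes of threshold $t$ and scale $R$, and $N_0$ counts the good ones. Let $Y_{t,R}$ be the estimates. For a sufficiently small $\varepsilon=1/\text{poly}$, all the sketches succeed with probability $0.99$, and then
$$\tfrac38W_{\rm good}-\varepsilon U\log_2(4J)\ \le\ \sum_{t,R}t\,Y_{t,R}\ \le\ W+\varepsilon U\log_2(4J).$$
By (5), the error is an arbitrarily small const multiple of $\mathrm{MST}/\alpha$. □

Theorems 3.1 and 3.3, with the dimension reduction above, prove Theorem 1.2.

## 4 A Lower Bound for Dynamic Streams

In the hard streams, $k$ players insert points that either form tight clusters across the players or are unrelated. A code prevents the players from coordinating their samples. Decoys, which are deleted at the end, prevent an early player from usefully passing a sample to a later one.

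Section 4.1 describes the streams. Section 4.2 bounds what two poorly informed observers can detect, and Section 4.3 completes the proof of Theorem 1.3.

### 4.1 The hard streams

Put $k=\lfloor2000\alpha\rfloor+1$ and $h=\lfloor D/2\rfloor$. We may assume $h/k^2\ge1+\log_2h$, since otherwise the theorem is trivial for small $c$. In particular, $h$ is large and $k\le\sqrt h$.

Choose a linear code $\mathcal C\subset\mathbb F_2^h$ of dimension $\lfloor h/2\rfloor$ such that both $\mathcal C$ and its dual have minimum distance at least $h/10$. A random subspace works, because at most $2^{0.47h}$ vectors have smaller weight.

Let $G=\mathbb F_2^h/\mathcal C$. Norms, inner products and densities on $G$ refer to the uniform probability measure. A *noisy copy* of $g\in G$ is $g+e$, where the bits of $e$ are independently 1 with probability $1/k^2$. Let $T$ be the corresponding self-adjoint averaging operator. The characters of $G$ are indexed by the dual code, so on functions of mean zero $T$ has norm at most
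$$(1-2/k^2)^{h/10}\le\lambda:=e^{-h/5k^2}.$$

Let $m\in[2^{h/100},2\cdot2^{h/100}]$ be a multiple of $k^2$, and put $m_j=m-jm/k^2$. Draw independent uniform centers $c_1,\dots,c_m\in G$. Player $j\in\{1,\dots,k\}$ has *real entries* $u_{j,1},\dots,u_{j,m}\in G$, distributed in one of two ways.

- **No.** All real entries are independent and uniform.
- **Yes.** For $i\le m_j$, the entry $u_{j,i}$ is a noisy copy of $c_i$, with independent noise. The remaining entries are independent and uniform.

Player $j$ places these entries in a list of length $m^5$ by a uniformly random injection. The other positions are filled with independent uniform *decoys*. Let $\mathcal D_j$ be this list with the real entries blanked out.

In turn, each player goes through the list and inserts all points of each coset. Each point is extended by $\lceil\log_2k\rceil$ coordinates encoding $j$, padded, and translated into $\{1,2\}^d$. Finally all decoy points are deleted, in an order determined by $\mathcal D_1,\dots,\mathcal D_k$. The stream has length at most $2^D$, and it is legal unless a list repeats a coset.

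Put $M=km|\mathcal C|$ and $f=\lceil\sqrt h\rceil$.

**Lemma 4.1.** *In the* No *case, with probability at least $0.99$ the stream is legal and both costs are at least $M\sqrt h/20$. In the* Yes *case, with probability at least $0.94$ it is legal and both costs are at most $100M\sqrt h/k$.*

*Proof.* Each list is uniformly distributed, so a repetition has probability at most $km^{10}/|G|$, which is negligible.

Two independent cosets are within Hamming distance $h/100$ with probability at most $2^{0.09h}/|G|$. So in the No case, with probability $0.99$, the stream is legal and the $M$ points are pairwise at Euclidean distance at least $\sqrt h/10$. This gives the bound on MST. For FL, each point either pays $\sqrt h/20$ for its connection or is closer than that to a facility, and no facility is that close to two points.

In the Yes case, at most $2M/k$ points belong to player 1 or to an entry $u_{j,i}$ with $i>m_j$. We connect or open each of them at cost at most $\sqrt{2h}$. Every other point has a corresponding point of player 1, at expected distance at most
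$$\big(2h/k^2+\lceil\log_2k\rceil\big)^{1/2}\le\sqrt{3h}/k.$$
Both expected costs are therefore at most $5M\sqrt h/k$, and Markov's inequality applies. □

Since $k>2000\alpha$, an $\alpha$-approximation distinguishes the two cases with advantage more than $1/4$.

### 4.2 Two poorly informed observers

For a probability density $\varphi$ on $G$, let $\mathrm{Ent}\,\varphi=\langle\varphi,\ln\varphi\rangle$ be its relative entropy.

**Lemma 4.2.** *Let $\varphi,\psi$ be independent random probability densities on $G$, with $E\varphi=\bar\varphi$ and $E\psi=1$. Let $\mathcal E$ be the event that both have relative entropy at most $\kappa$. Then*
$$E\big[\,|\langle\varphi,T\psi\rangle-1|\cdot\mathbf 1_{\mathcal E}\big]\le36\kappa^2+12\lambda\kappa+2\|\bar\varphi-1\|_1.$$

*Proof.* If $\mathrm{Ent}\,\varphi\le\kappa$, put $a=\min\{\varphi,2\}-1$ and $b=(\varphi-2)_+$. Otherwise put $a=b=0$. Define $a',b'$ from $\psi$ in the same way. The quantity to be bounded is $E|\langle a+b,T(a'+b')\rangle|$.

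For $x\ge0$ we have $3(x\ln x-x+1)\ge(\min\{x,2\}-1)^2+(x-2)_+$. Hence $\|a\|_2^2+\|b\|_1\le3\kappa$. Also $|a|\le1$, and the mean of $a$ is $-\|b\|_1$. The same holds for $a',b'$.

Put $\omega=9\kappa^2+3\lambda\kappa$. Separating the mean from the rest of the function gives $|\langle a,Ta'\rangle|\le\omega$.

Call a function $g$ *small* if $0\le g\le1$ and $\|g\|_1\le3\kappa$. Then $\|g\|_2^2\le3\kappa$. For small $g,g'$, the same separation bounds each of
$$\langle|Ta|,g\rangle,\qquad\langle|Ta'|,g\rangle,\qquad\langle g,Tg'\rangle$$
by $\omega$.

The function $Eb'$ is small, because $b'\le\psi$. Since $Eb\le\bar\varphi$, the function $Eb$ is the sum of a small function and a nonnegative function of $L_1$ norm at most $\|\bar\varphi-1\|_1$. Using independence, $|Ta'|\le1$ and $TEb'\le1$, we obtain
$$\begin{aligned}
E|\langle a,Tb'\rangle|&\le E\langle|Ta|,Eb'\rangle\le\omega,\\
E|\langle b,Ta'\rangle|&\le E\langle Eb,|Ta'|\rangle\le\omega+\|\bar\varphi-1\|_1,\\
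E\langle b,Tb'\rangle&=\langle Eb,TEb'\rangle\le\omega+\|\bar\varphi-1\|_1.
\end{aligned}$$
Adding the four bounds proves the lemma. □

### 4.3 Changing one entry at a time

Fix the random bits of an algorithm that uses $s\ge1$ bits of memory, and define its behavior on illegal streams arbitrarily. Let $S_j$ be its state after player $j$. Its output is a function of $(S_k,\mathcal D_1,\dots,\mathcal D_k)$. We write TV for total variation distance and $\mathbf c=(c_1,\dots,c_m)$.

**Lemma 4.3.** *In the* Yes *case, $(\mathbf c,S_j)$ is within $j\sqrt s/m^2$ in* TV *of a pair in which the centers and the state are independent.*

*Proof.* By induction, we may replace $S_{j-1}$ by a state independent of $\mathbf c$, at a cost of $(j-1)\sqrt s/m^2$. Fix its value. Then $S_j$ is an $s$-bit function of a uniform list, and this list is independent of the injection.

The injection is distributed as one of $m^4$ random injections with disjoint images. The corresponding blocks of the list are independent, so their mutual informations with $S_j$ sum to at most $s$. Thus $S_j$ has at most $s/m^4$ bits of information about the real entries of player $j$, and hence about $\mathbf c$. Pinsker's inequality completes the induction. □

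**Lemma 4.4.** *Put $s'=s+2\ln m$. The output distributions in the two cases differ in* TV *by at most*
$$\frac{2k+8k^2\sqrt s+36k^5s'^2}{m}+12k^3\lambda s'.$$

*Proof.* Pass from No to Yes by turning one entry at a time into a noisy copy, in order of $j$ and then of $i\le m_j$. There are at most $km$ steps. Consider the step for $u=u_{j,i}$. Let $P_0$ and $P_1$ be the distributions before and after it, and put
$$Z=(S_{j-1},c_1,\dots,c_{i-1}),\qquad A=(\mathcal D_1,\dots,\mathcal D_{j-1}),\qquad B=(S_j,\mathcal D_j).$$
The later players have independent inputs under both distributions. It therefore suffices to compare the two laws of $(Z,A,B)$.

Under $P_0$, and given $Z$, the pairs $(A,c_i)$ and $(B,u)$ are independent, and $u$ is uniform. Let $\varphi$ be the conditional density of $c_i$ given $(Z,A)$, and let $\psi$ be that of $u$ given $(Z,B)$, both under $P_0$. Given $Z$, these densities are independent and $E[\psi\mid Z]=1$.

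The density of $P_1$ with respect to $P_0$ is the kernel of $T$ evaluated at $(c_i,u)$. So the likelihood ratio of $(Z,A,B)$ is $\langle\varphi,T\psi\rangle$, and the distance to be bounded is
$$E_{P_0}\big(1-\langle\varphi,T\psi\rangle\big)_+. \tag{9}$$

We next bound the two entropies. The tuple $(c_i,\dots,c_{m_{j-1}})$ has at least $m/k^2$ members. It is uniform and independent of $(A,c_1,\dots,c_{i-1})$. Except with probability $m^{-2}$, the observed value of $S_{j-1}$ has conditional probability at least $2^{-s}m^{-2}$ given the latter variables. In that case the conditional density of the tuple given $(Z,A)$ is at most $2^sm^2$, so its relative entropy is at most $s'$.

The members of the tuple are exchangeable given $(Z,A)$. Indeed, every earlier player holds a noisy copy of each of them, and permuting their indices, together with the injections, leaves the lists unchanged. Relative entropy with respect to a product measure is superadditive, so
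$$\mathrm{Ent}\,\varphi\le\kappa:=k^2s'/m.$$

The same argument applies to $(u_{j,i},\dots,u_{j,m})$, which is uniform and independent of $(Z,\mathcal D_j)$, with $S_j$ as the observed state. It shows that $\mathrm{Ent}\,\psi\le\kappa$ except with probability $m^{-2}$.

Finally, $\bar\varphi=E[\varphi\mid Z]$ is the conditional density of $c_i$ given $Z$. By Lemma 4.3 and the triangle inequality, $E\|\bar\varphi-1\|_1\le4k\sqrt s/m^2$.

The integrand in (9) is at most 1. Applying Lemma 4.2 conditionally on $Z$, we bound (9) by
$$2m^{-2}+36\kappa^2+12\lambda\kappa+8k\sqrt s/m^2.$$
Summing over the steps proves the lemma. □

*Proof of Theorem 1.3.* If $s'\le\min\{1/\lambda,\sqrt m\}/100k^3$, then the bound in Lemma 4.4 is below $1/4$ for every choice of the random bits. This contradicts Lemma 4.1. Therefore
$$s+2\ln m>\frac{\min\{e^{h/5k^2},\,2^{h/200}\}}{100k^3}.$$
Since $h=\lfloor D/2\rfloor$, $k=\Theta(\alpha)$, $k\le\sqrt D$ and $\ln m=O(D)$, the theorem follows. □

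Lemma 4.3 depends on the decoys, and so on deletions. The main question we leave open is whether streams of insertions alone admit a better tradeoff.
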